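\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mypara}[1]{\medskip\noindent{\bf #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\score}{\operatorname{sc}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\Grow}{\textnormal{\textsc{Grow}}}
\newcommand{\Fresh}{\textnormal{\textsc{Fresh}}}
\newcommand{\Walk}{\textnormal{\textsc{Walk}}}
\newcommand{\Greedy}{\textnormal{\textsc{Greedy}}}
\newcommand{\Select}{\textnormal{\textsc{Select}}}

\title{Nearly Tight Approximations for Group and Polymatroid Steiner Tree
in Planar Digraphs and Undirected Graphs}
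\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Directed Polymatroid Steiner Tree asks for a cheapest rooted out-tree whose
vertices have full rank $k=f(V)$ in a given polymatroid $f$. It includes the
Group and Covering Steiner Tree problems. For planar digraphs, Chekuri, Jain,
Kulkarni, Zheng and Zhu \cite{CJKZZ} gave polynomial-time approximations whose
ratios contain three logarithmic factors, one of them due to a tree embedding.
The known ratios in undirected graphs have the same form. We replace the
embeddings by recursions that track the endpoints of long paths, and obtain the
following deterministic polynomial-time results for every fixed $\eps>0$.
\begin{itemize}
\item Directed Group, Covering and Polymatroid Steiner Tree admit an
$O(\log^{2+\eps}k)$-approximation in planar digraphs. The exponent $2$ is best
possible, since Group Steiner Tree is $\log^{2-\eps}k$-hard on trees \cite{HK}.
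\item The same ratio holds in \emph{arbitrary} undirected graphs. For Group
Steiner Tree this improves the $O(\log^2 n\log k)$ bound that follows from
\cite{GKR,FRT}.
\item Both results hold with any number of roots.
\end{itemize}
\end{abstract}

\section{Introduction}

We study rooted network design problems in which a solution chooses the
vertices it connects, subject to a covering requirement. The input always
includes a digraph $G=(V,E)$ on $n$ vertices, costs $c:E\to\mathbb Q_{\ge0}$
and a root $r$. An \emph{$r$-tree} is an out-tree of $G$ with root $r$.

\mypara{Directed Group Steiner Tree (DGST):} Given groups
$S_1,\dots,S_k\subseteq V$, find a cheapest $r$-tree that meets every group.
When all groups are singletons this is Directed Steiner Tree (DST).

\mypara{Directed Covering Steiner Tree (DCST):} Each group $S_i$ comes with an
integer $k_i$, and the tree must contain $k_i$ of its vertices. Here
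$k=\sum_i k_i$.

\mypara{Directed Polymatroid Steiner Tree (DPST):} Given a value oracle for a
monotone submodular function $f:2^V\to\mathbb Z_{\ge0}$ with $f(\emptyset)=0$,
find a cheapest $r$-tree $T$ with $f(V(T))=f(V)$. Here $k=f(V)$.

\medskip
The function $f(X)=\sum_i\min\{k_i,|X\cap S_i|\}$ shows that DPST contains the
other two problems. We write GST, CST and PST for the undirected versions. A
vertex $v$ with $f(\{v\})>0$ is a \emph{terminal}, and $N$ is the number of
terminals.

On trees these problems are well understood. Garg, Konjevod and Ravi \cite{GKR}
gave an $O(\log N\log k)$-approximation for GST, and Calinescu and Zelikovsky
\cite{CZ} gave an $O(\log^{1+\eps}n\log k/(\eps\log\log n))$-approximation for
PST. Halperin and Krauthgamer \cite{HK} proved that, for every fixed $\eps>0$,
GST on trees has no polynomial-time $\log^{2-\eps}k$-approximation unless
$\mathrm{NP}\subseteq\mathrm{ZTIME}(n^{\mathrm{polylog}\,n})$.

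Larger graph classes have been handled by reduction to trees, which costs a
third logarithm. In undirected graphs the reduction is a probabilistic
embedding \cite{FRT}. In planar digraphs, Chekuri, Jain, Kulkarni, Zheng and
Zhu \cite{CJKZZ} extracted an embedding from the DST algorithm of Friggstad and
Mousavi \cite{FM}. Their main theorem gives the ratios
\[
O(\log^2N\log k)\ \text{ for DGST and DCST},\qquad
O\!\left(\frac{\log^{1+\eps}n\,\log N\,\log k}{\eps\log\log n}\right)
\ \text{ for DPST}.
\]
To our knowledge these are still the best polynomial-time bounds. Two questions
arise.
\begin{itemize}
\item \emph{Can the third logarithm be avoided in planar digraphs?}
\item \emph{Can it be avoided in general undirected graphs?}
\end{itemize}

\subsection{Results}

We answer both questions affirmatively, up to an arbitrarily small power of the
logarithm. Throughout, $\kappa=\min\{N,k\}$. In asymptotic bounds every
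logarithm is taken to be at least $1$.

\begin{theorem}\label{thm:planar}
For every fixed $\eps\in(0,1]$, DPST in planar digraphs has a deterministic
polynomial-time $O(\log^{1+\eps}\kappa\,\log k)$-approximation. In particular,
DGST, DCST and DPST in planar digraphs can be approximated within
$O(\log^{2+\eps}k)$.
\end{theorem}

This saves almost a full logarithm over each bound of \cite{CJKZZ}, and it
gives a ratio that depends on $k$ alone. A tree directed away from its root is
a planar digraph, so by \cite{HK} the exponent of $\log k$ cannot be lowered
below $2$.

Our second theorem makes no structural assumption on the graph.

\begin{theorem}\label{thm:undir}
For every fixed $\eps\in(0,1]$, PST in undirected edge-weighted graphs has a
deterministic polynomial-time
$O\!\left(\frac{\log^{1+\eps}\kappa\,\log k}{\eps\log\log\kappa}\right)$-approximation.
In particular, GST, CST and PST can be approximated within $O(\log^{2+\eps}k)$.
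\end{theorem}

Thus the ratio that \cite{CZ} obtained on trees holds in all undirected graphs.

\mypara{Multi-root versions:} Here several roots are given, and the set of
vertices reachable from them must have full rank. Merging the roots may destroy
planarity, so this version needs a separate statement.

\begin{theorem}\label{thm:multi}
Theorems~\ref{thm:planar} and~\ref{thm:undir} hold, with the same ratios, for
any number of roots.
\end{theorem}

\begin{remark}\label{rem:tradeoff}
The running times are $n^{O(1/\eps)}$, and we do not know how to remove $\eps$
in polynomial time. Another setting of the parameters gives the ratio
$O(\log\kappa\,\log\log\kappa\,\log k)$ in planar digraphs in time
$n^{O(1)}\kappa^{O(\log\log\kappa)}$, and the ratio $O(\log\kappa\,\log k)$ in
undirected graphs in time $n^{O(\log\log\kappa)}$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:planar} also covers node weights, because the weight of a
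vertex can be added to each edge entering it.
\end{remark}

\subsection{Overview of Ideas}

Our starting point is a multiway form of the recursive greedy algorithm of
Chekuri and P\'al \cite{CP}. It appears in Rohwedder and Zenklusen
\cite[Appendix~A]{RZ} and is based on unpublished work of Fischer and
Rohwedder. The unknown optimal path is cut into $t$ pieces, and a dynamic
program guesses the cut points one at a time. Each level of the recursion adds
only $O(t)$ to the ratio. Following \cite{Roh}, we let one call return
solutions for all possible endpoints.

With $t=\log^{\eps}\kappa$ the depth is $O(\log\kappa/(\eps\log\log\kappa))$.
The recursion therefore has polynomial size if a typical level offers only
polylogarithmically many cut points. Such a number allows cut points accurate
enough that the errors of \emph{all} levels add up to $O(\opt)$, whereas a tree
embedding pays $O(\opt)$ at \emph{each} level. Our contribution is to construct
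such cut points, and in the directed case to pass from paths to trees.

In an undirected graph an optimal tree can be replaced by a tour. We build a
fine net that gives priority to vertices with many other vertices nearby, and
cut the tour only near the first few net points. A long part of the tour that
avoids these points lies in a sparse area, where later guesses are cheaper. The
total guessing cost telescopes over the scales, as the ratios of ball sizes do
in the analysis of \cite{FRT}.

A directed tree cannot be replaced by a tour. We view it as a \emph{comb}: a
path, called the spine, with shallow subtrees attached. As in \cite{FM,CJKZZ}
we use Thorup's shortest path separators \cite{Tho}, but we usually do not buy
them. They serve as places to cut the spine. This creates two difficulties.

First, a directed separator path can be traversed in one direction only, so a
crossing cannot be rounded to a fixed nearby point. We choose intervals of the
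path according to the values that the dynamic program has already computed. The
first vertex of each interval is then nearly as good as any other, and it
reaches all of them. This adapts Thorup's $\eps$-covers; a related adaptive
subdivision is used in \cite{HHJK}.

Second, the spine may stay in a small region while its subtrees leave that
region. We keep a \emph{fence} of unbought separator paths around the region,
and choose later separators so that the fence becomes small. Buying a small
fence separates the escaping subtrees from the spine. We double the waiting
time between purchases, so each spine is charged only $O(\log\log\kappa)$
times.

\subsection{More on related work}

\mypara{Directed Steiner Tree:} In general digraphs, polylogarithmic ratios are
known in quasi-polynomial time \cite{CCC}, the best being
$O(\log^2k/\log\log k)$ \cite{GLL,GN}. In planar digraphs, \cite{FM} gives
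$O(\log k)$ in polynomial time, and \cite{CJKZZ} bounds the integrality gap of
the cut relaxation by $O(\log^2k)$. We do not improve these two bounds for DST
itself. Later work on planar digraphs treats Steiner forest \cite{CJ1} and
length constraints \cite{CJ2,HHJK}.

\mypara{Group, Covering and Polymatroid Steiner Tree:} CST was studied in
\cite{KRS,GS}. The tree algorithm of \cite{CZ} builds on the combinatorial
algorithm of Chekuri, Even and Kortsarz \cite{CEK}, which already uses fan-out
$\log^\eps n$ to make recursive greedy polynomial. Chalermsook, Das,
Laekhanukit and Vaz \cite{CDLV} avoided the embedding loss for GST in graphs of
bounded treewidth.

\mypara{Submodular orienteering:} For walks with a hard length bound in general
digraphs, \cite{RZ} gives a polynomial-time $O(n^\eps)$-approximation. Rohwedder
\cite{Roh} improved this to $2^{O(\sqrt{\log n\log\log n})}$.

\subsection{Preliminaries}

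We assume that the instance is feasible, $n\ge2$ and $k\ge1$. Running times
omit factors polynomial in the bit lengths of the costs and of the values of
$f$. The algorithms take an integer parameter $t$ with $2\le t\le\kappa+1$. Set
\[
h=\min\{j\in\mathbb Z: t^j>\kappa\},\qquad
\tau=\max\{2t,\lceil (n+1)^{1/h}\rceil\},\qquad q=6t,\qquad \alpha_b=2+qb .
\]
Since $t^h\le t\kappa$, we have $t^h=n^{O(1)}$ and $n<\tau^h=n^{O(1)}$.

\mypara{Graph notation.} We write $d(u,v)$ for distance under $c$, and $d(X,v)$
for the distance to $v$ from the nearest vertex of $X$. A \emph{root path} of a
rooted tree is a tree path that starts at the root. The \emph{depth} of the
tree is the largest cost of a root path. Paths and trees may consist of a
single vertex.

\mypara{Submodular functions.} For a monotone submodular function $g$, let
$g_X(M)=g(X\cup M)-g(X)$. Subgraphs are identified with their vertex sets when
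they are arguments of $g$. The function $g_X$ is monotone, submodular and
subadditive.

\begin{lemma}\label{lem:group}
Let $\lambda>0$. A sequence of items with nonnegative weights of total at most
$2t\lambda$ can be divided into at most $q$ consecutive groups, each of which
is a single item or has weight less than $\lambda$.
\end{lemma}
\begin{proof}
Put an item in bucket $\lfloor x/\lambda\rfloor$, where $x$ is the total weight
before it. Divide each nonempty bucket into its last item and the rest. This
gives at most $2(2t+1)\le q$ groups.
\end{proof}

\section{Recursive Greedy with Profits}\label{sec:profit}

In Sections~\ref{sec:profit}--\ref{sec:undir} we fix a graph in which $r$
reaches every vertex, and a monotone submodular function
$g:2^V\to\mathbb Q_{\ge0}$. A \emph{partial solution} is a subgraph that
contains $r$ and in which $r$ reaches every vertex. For partial solutions
$D\subseteq X$ and $\alpha\ge0$, define the \emph{profit}
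\[
\pi_\alpha(X\mid D)=\alpha\,\bigl(g(X)-g(D)\bigr)-\bigl(c(X)-c(D)\bigr).
\]
The profit is nondecreasing in $\alpha$, and adding edges to $X$ lowers it by
at most their cost. The next lemma is a Lagrangian form of the additive loss in
recursive greedy \cite{CP,RZ}.

\begin{lemma}[Chaining]\label{lem:chain}
Let $D\subseteq X\subseteq X'$ be partial solutions, let $M,M'\subseteq V$, and
let $\beta\ge\alpha\ge0$. If
\[
\pi_\beta(X\mid D)\ge g_D(M)-\psi\quad\text{and}\quad
\pi_\alpha(X'\mid X)\ge g_X(M')-\psi',
\]
then $\pi_{\beta+1}(X'\mid D)\ge g_D(M\cup M')-\psi-\psi'$.
\end{lemma}
\begin{proof}
We have
$\pi_{\beta+1}(X'\mid D)\ge\pi_\beta(X\mid D)+(g(X)-g(D))+\pi_\alpha(X'\mid X)$.
Monotonicity gives $g(X)-g(D)+g_X(M')\ge g_D(M')$. Subadditivity gives
$g_D(M)+g_D(M')\ge g_D(M\cup M')$.
\end{proof}

We use two subroutines. The first, $\Greedy(D)$, starts with $X=D$. While some
vertex $v$ has $g_X(\{v\})>d(X,v)$, it adds a shortest path from $X$ to $v$.
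Each step adds a new vertex, so there are at most $n$ steps.

\begin{lemma}\label{lem:greedy}
For $X=\Greedy(D)$ and every $M\subseteq V$, we have
$\pi_2(X\mid D)\ge g_D(M)-\sum_{v\in M}d(D,v)$.
\end{lemma}
\begin{proof}
Each step gains more than it costs, so $\pi_2(X\mid D)\ge g(X)-g(D)$. At
termination $g_X(M)\le\sum_{v\in M}d(X,v)\le\sum_{v\in M}d(D,v)$. Finally,
$g(X)-g(D)\ge g_D(M)-g_X(M)$.
\end{proof}

The second subroutine is $\Select_D(\cC,\beta)$, where $\cC$ is a nonempty list
of partial solutions containing $D$, called \emph{candidates}. For every vertex
$y$ it computes the \emph{score}
\[
\score(y)=\max_{X\in\cC}\ \bigl(\pi_\beta(X\mid D)-d(X,y)\bigr).
\]
It returns a table whose entry $X[y]$ is a maximizing candidate together with a
shortest path from that candidate to $y$. Hence $y\in V(X[y])$, and
\begin{equation}\label{eq:select}
\pi_\beta(X[y]\mid D)\ \ge\ \score(y)\ \ge\ \pi_\beta(X'\mid D)
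\qquad\text{for every }X'\in\cC\text{ that contains }y.
\end{equation}

The goal of the next two sections is the following object.

\begin{definition}
An \emph{$(\alpha,\Lambda)$-oracle} takes $(G,c,r,g)$ and returns a partial
solution $X$ such that
\[
\pi_\alpha(X\mid\{r\})\ \ge\ g_{\{r\}}(M)-\Lambda\,\bigl(c(T^*)+|M|\bigr)
\]
for every $r$-tree $T^*$ with $c(T^*)\le t^h/4$ and every $M\subseteq V(T^*)$
with $|M|<t^h$.
\end{definition}

Section~\ref{sec:density} turns such an oracle into an
$O(\alpha\Lambda\log k)$-approximation.

\section{An Oracle for Directed Planar Graphs}\label{sec:planar}

\begin{theorem}\label{thm:planar-oracle}
Planar digraphs have an $(O(th),O(t^2\log 2h))$-oracle with running time
$n^{O(1)}h^{O(h)}$.
\end{theorem}

Planarity is used only through the following multiway version of the usual
separator theorem. Its proof is standard and is given in
Appendix~\ref{app:sep}.

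\begin{lemma}\label{lem:sep}
Let $H$ be a connected undirected planar graph with a rooted spanning tree and
two nonnegative vertex weight functions. In polynomial time one can find a
nonempty family of $O(\tau)$ root paths, and a partition of the remaining
vertices into $O(\tau)$ parts, such that:
\begin{enumerate}
\item each part has at most a $1/\tau$ fraction of each total weight;
\item for each part $U$, all neighbors of $U$ outside $U$ lie on at most six of
the paths, called the \emph{boundary paths} of $U$.
\end{enumerate}
Parts may be empty, and there is at least one part.
\end{lemma}

\subsection{The algorithm}

For $0\le i\le h$ let $L_i=3t^{i+1}$. A \emph{level-$i$ frame} for a partial
solution $D$ is a triple $(Z,R,\cF)$ consisting of:
\begin{itemize}
\item a \emph{region} $R\subseteq V$;
\item a nonempty \emph{start set} $Z\subseteq R\cap V(D)$ with $G[Z]$ weakly
connected;
\item a \emph{fence} $\cF$, which is a family of vertex-disjoint dipaths, each
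disjoint from $R$ and of cost at most $L_i$.
\end{itemize}
The \emph{fresh frame} for $D$ is $(V(D),V,\emptyset)$.

The procedure $\Grow$ receives $D$, a level-$i$ frame, a set $A\subseteq V$ of
\emph{active} vertices, the level $i$, and a bound $b$ on the recursion depth.
It returns a table of partial solutions containing $D$. We write
$\Fresh(D,A,i,b)$ for a call with the fresh frame.

\mypara{Procedure $\Grow(D,(Z,R,\cF),A,i,b)$.}
Let $A'=(A\cap R)\setminus V(D)$ and $\cC=\{\Greedy(D)\}$. If $i\ge1$ and
$b\ge1$, perform all four steps below. Then return $\Select_D(\cC,\alpha_b)$.
\begin{enumerate}
\item \textbf{Split.} Let $X_0=D$. For $j=1,\dots,q$, let
$X_j=\Fresh(X_{j-1},A,i,b-1)[r]$ and add $X_j$ to $\cC$.

\item \textbf{Descend.} Let $X=\Fresh(D,A,i-1,b-1)[r]$. By deleting edges,
break each fence path into at most $t$ subpaths of cost at most $L_{i-1}$. Call
the resulting fence $\cF^-$. Add all entries of
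$\Grow(X,(Z,R,\cF^-),A,i-1,b-1)$ to $\cC$.

\item \textbf{Enclose.} Start with $D'=D$. For each fence path that has a
vertex $v$ with $d(D,v)\le L_i$, take the first such $v$. Add to $D'$ a
shortest path from $D$ to $v$ and the part of the fence path after $v$. Let
$X=\Fresh(D',A,i-1,b-1)[r]$. Add all entries of $\Fresh(X,A',i,b-1)$ to $\cC$.

\item \textbf{Cut.} Add to $\cC$ the lists $\cC_1,\dots,\cC_q$ constructed
next.
\end{enumerate}

\mypara{The separator.} In $G[R\cup V(\cF)]$, contract $Z$ to a vertex $z$ and
contract each fence path to a \emph{fence vertex}. Delete all edges leaving
fence vertices. Then delete all vertices at distance more than $L_i$ from $z$.
The resulting digraph $H$ is planar. Its vertices in $R\setminus Z$ are called
\emph{ordinary}.

Apply Lemma~\ref{lem:sep} to the underlying graph of $H$ and a shortest path
out-tree from $z$. The two weight functions are the indicator of $A'$ and the
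indicator of the fence vertices. Fence vertices are leaves of the tree, so a
root path contains at most one of them. The ordinary vertices of a root path,
if there are any, form a dipath of $G$ of cost at most $L_i$. For the root
paths given by the lemma, we call these dipaths \emph{separator paths}. A
\emph{separator vertex} is a vertex of $Z$ or of a separator path.

\mypara{The rounds.} Let $\eta=t^i/(2qh)$ and $\cC_0=\{D\}$. For
$j=1,\dots,q$, round $j$ computes the scores $\score(\cdot)$ and the table
$X[\cdot]$ of $\Select_D(\cC_{j-1},\alpha_{b-1}+j-1)$. For $v$ on a separator
path, let $\pos(v)$ be its distance from $z$ in $H$, and let
\[
\theta(v)=\score(v)-\score(r)+2\pos(v).
\]
Divide each separator path into maximal subpaths on which
$\lfloor\theta/\eta\rfloor$ is constant. These subpaths and the set $Z$ are the
\emph{gates} of the round. For a subpath $Z'$ with first vertex $y$, let
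$D(Z')$ be the union of $X[y]$ and the path $Z'$. Let $D(Z)=X[r]$.

For a part $U$, let $R_U$ be its set of ordinary vertices. For a part $U$ and a
gate $Z'$, let $\cF_{U,Z'}$ consist of the following paths.
\begin{itemize}
\item The paths of $\cF$ whose fence vertex lies in $U$ or on a boundary path
of $U$. There are at most $|\cF|/\tau+6$ of these.
\item At most $12$ disjoint subpaths of separator paths, covering exactly the
ordinary vertices outside $Z'$ on the boundary paths of $U$. To obtain them,
partition the ordinary vertices of the boundary paths into at most six downward
paths of the tree. Removing $Z'$ cuts each of these into at most two.
\end{itemize}
Then $(Z',R_U\cup Z',\cF_{U,Z'})$ is a level-$i$ frame for $D(Z')$, and
\begin{equation}\label{eq:shrink}
|\cF_{U,Z'}|\le|\cF|/\tau+18,\qquad
\bigl|(A\cap(R_U\cup Z'))\setminus V(D(Z'))\bigr|\le|A'|/\tau .
\end{equation}
The list $\cC_j$ consists of all entries returned by the calls
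\begin{align}
&\Grow\bigl(D(Z'),(Z',R,\cF),A,i,b-1\bigr)
 &&\text{for each gate $Z'$},\label{call:short}\\
&\Grow\bigl(D(Z'),(Z',R_U\cup Z',\cF_{U,Z'}),A,i,b-1\bigr)
 &&\text{for each gate $Z'$ and part $U$}.\label{call:part}
\end{align}
This completes the description of the algorithm.

\begin{lemma}\label{lem:gates}
Each round has $O(\tau t^2h)$ gates. In round $j$, every separator vertex $u$
lies in a gate $Z'$ with
$\pi_{\alpha_{b-1}+j-1}(D(Z')\mid D)\ge\score(u)-2\eta$.
\end{lemma}
\begin{proof}
The triangle inequality gives $\score(v')\ge\score(v)-d(v,v')$. So both
$\score+\pos$ and $\pos$ are nondecreasing along a separator path. Every
candidate contains $Z$, so $\score(r)-\pos(v)\le\score(v)\le\score(r)$.
Therefore $\theta$ is nondecreasing along the path and takes values in
$[0,2L_i]$. Each of the $O(\tau)$ paths yields at most $2L_i/\eta+1=O(t^2h)$
gates.

If $u\in Z$, the gate $Z$ works because $\score(u)\le\score(r)$. Otherwise let
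$Z'$ be a subpath gate containing $u$, with first vertex $y$. For every
$v\in Z'$, both $\pos(v)-\pos(y)$ and $\score(v)-\score(y)$ are at most
$\theta(v)-\theta(y)<\eta$. Thus $c(Z')<\eta$ and $\score(y)>\score(u)-\eta$.
The claim follows from \eqref{eq:select}.
\end{proof}

\subsection{Combs}

Fix an $r$-tree $T^*$. The objects in this subsection are used only in the
analysis.

\begin{definition}
A \emph{level-$i$ comb} is a triple $W=(P,\cT,M)$. The \emph{spine} $P$ is a
dipath of $T^*$ with $c(P)\le2t^{i+1}$. The \emph{teeth} $\cT$ form a finite
family of subtrees of $T^*$, each rooted on $P$ and of depth at most $t^i$. The
\emph{marks} $M$ form a set of vertices of the teeth. We write $c(\cT)$ for the
sum of the costs of the teeth. The comb starts and ends where $P$ does. It is
\emph{long} if $c(P)>t^i$, and \emph{short} otherwise.
\end{definition}

A comb \emph{fits} $D$ and a frame $(Z,R,\cF)$ if:
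\begin{itemize}
\item[(F1)] $P$ starts in $Z$;
\item[(F2)] $R$ contains the roots of all teeth, and all vertices of $P$ except
possibly the last;
\item[(F3)] every root path of a tooth that avoids $V(D)\cup V(\cF)$ lies in
$R$.
\end{itemize}
Fitting is preserved when $D$ grows. A comb that starts in $V(D)$ fits the
fresh frame.

\begin{lemma}\label{lem:thin}
Let $(P,\cT,M)$ be a short level-$i$ comb with $i\ge1$. There are level-$(i-1)$
combs $W_j=(P_j,\cT_j,M_j)$, $0\le j\le J$, all starting where $P$ starts, such
that:
\begin{enumerate}
\item the sets $M_j$ partition $M$;
\item $P_0=P$, and each tooth in $\cT_0$ is a subtree of a tooth in $\cT$ with
the same root;
\item $\sum_{j\ge1}c(P_j)\le2t\,\bigl(c(\cT)-\sum_{j\ge0}c(\cT_j)\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We partition the edges of any subtree $T$ into dipaths of cost more than
$t^{i-1}$ and subtrees of depth at most $t^{i-1}$. The subtrees will cover
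$V(T)$. One of them, the \emph{top}, will have the same root as $T$. Each other
subtree will be assigned to one of the dipaths that contains its root.

If $T$ has depth at most $t^{i-1}$, it is its own top. Otherwise let $Q$ be a
costliest root path, and make it one of the dipaths. Deleting the edges of $Q$
leaves components rooted on $Q$. Decompose them recursively and assign their
tops to $Q$. The top of $T$ is its root alone.

Apply this to every tooth, and let $\cT_0$ consist of the tops of the teeth.
Each dipath $Q$ gives a comb whose teeth are the subtrees assigned to $Q$. Its
spine is the path of $T^*$ from the start of $P$ to the end of $Q$. This spine
costs at most $c(P)+t^i\le2t^i<2t\,c(Q)$. So the comb has level $i-1$, and
summing over $Q$ gives item 3. Finally, give each mark to one comb that has a
tooth containing it.
\end{proof}

We now say which parts of $T^*$ a call must compete with.

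\begin{definition}\label{def:witness}
A \emph{witness} for the call $\Grow(D,(Z,R,\cF),A,i,b)$ is one of the
following.

\smallskip\noindent
(a) A level-$i$ comb $(P,\cT,M)$ that fits $D$ and the frame, with
$M\subseteq A$, together with integer labels $(a,m,p,w,e)$ such that
\begin{gather*}
m,e\ge0,\qquad 0\le w\le p,\qquad 1\le p\le2h,\qquad a+p\le h+1,\\
|A|<\tau^a,\qquad |M|<t^m,\qquad |(A\cap R)\setminus V(D)|<\tau^{a-w},
\qquad |\cF|\le36\,t^e .
\end{gather*}
Its \emph{rank} is $4i+3a+m+e+(p-w)$, plus $1$ if the comb is long.

\smallskip\noindent
(b) If the frame is fresh, a \emph{bundle}: a finite family of level-$i$ combs
that start in $V(D)$ and have disjoint sets of marks, whose union $M$ is
contained in $A$. A bundle has integer labels $a\le h$ and $m\ge0$ with
$|A|<\tau^a$ and $|M|<t^m$. Its rank is $4i+3a+m+3$, and by convention it ends
at $r$.
\end{definition}

The label $e$ measures how far the fence is from being cheap. The label $w$
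counts the times the region has shrunk, while the fence was cheap, since the
last purchase. When $w$ reaches $p$ and the fence is cheap, we buy the fence
and double $p$.

To account for costs, let
\[
\rho(b,p)=1+\frac bh+216\,t\log_2\frac{2h}{p},\qquad
\Lambda=2t\,\rho(9h,1)=O(t^2\log2h).
\]
The \emph{price} of a comb $W=(P,\cT,M)$ with label $p$, in a call with depth
bound $b$, is
\[
\Psi_{b,p}(W)=\rho(b,p)\,c(P)+\Lambda\,c(\cT)+3t\,|M|.
\]
The price of a bundle is the sum of $\Psi_{b,1}$ over its combs. For
$1\le b\le9h$ we have $2t\,\rho(b-1,1)\le\Lambda$. Hence the combs that
Lemma~\ref{lem:thin} produces from $W$ satisfy
\begin{equation}\label{eq:thin}
\Psi_{b-1,p}(W_0)+\sum_{j\ge1}\Psi_{b-1,1}(W_j)\ \le\ \Psi_{b,p}(W).
\end{equation}

\subsection{Analysis}

\begin{lemma}\label{lem:main}
Consider a call $\Grow(D,(Z,R,\cF),A,i,b)$ with $0\le b\le9h$, and a witness
with marks $M$, end $y$ and price $\Psi$. Suppose that $M=\emptyset$, or $i=0$,
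or the rank is at most $b$. Then the returned table satisfies
\[
\pi_{\alpha_b}(X[y]\mid D)\ \ge\ g_D(M)-\Psi .
\]
\end{lemma}

\begin{proof}
Suppose first that $M=\emptyset$ or $i=0$. Then every mark is within distance
$2t+1\le3t$ of $D$. Also $d(D,y)\le c(P)$ for a comb, and $d(D,y)=0$ for a
bundle. By Lemma~\ref{lem:greedy}, the candidate $\Greedy(D)$ gives
$\score(y)\ge g_D(M)-\Psi$, as required.

Otherwise $i,a,m\ge1$. The rank is then positive, so $b\ge1$ and all four steps
are performed. We use induction on $b$. By \eqref{eq:select}, it suffices to
find a candidate $X$ containing $y$ with $\pi_\beta(X\mid D)\ge g_D(M)-\Psi$
for some $\beta\le\alpha_b=\alpha_{b-1}+q$. In each case below, the witnesses
passed to recursive calls have smaller rank than the given one, so the
induction hypothesis applies to them.

\mypara{Case 1: the witness is a bundle.} Apply Lemma~\ref{lem:group} to its
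combs, weighted by their numbers of marks, with $\lambda=t^{m-1}$. A group with
fewer than $t^{m-1}$ marks is a bundle with labels $(a,m-1)$. Any other group
is a single comb, which we label $(a,m,1,0,0)$. In both cases the rank is at
most $4i+3a+m+2$.

The $j$th group is a witness for the $j$th call of Split, and the prices of the
groups sum to at most $\Psi$. Start from $\pi_{\alpha_{b-1}}(D\mid D)=0$ and
apply Lemma~\ref{lem:chain} once per group. If there are $J\le q$ groups, then
$X_J$ is the required candidate.

\mypara{Case 2: the witness is a short comb.} Apply Lemma~\ref{lem:thin}. The
combs $W_1,\dots,W_J$ form a bundle with labels $(a,m)$ for the first call of
Descend. Its rank is $4i+3a+m-1$.

Since $V(\cF^-)=V(\cF)$ and $|\cF^-|\le t|\cF|$, the comb $W_0$ is a witness
for the second call, with labels $(a,m,p,w,e+1)$. Its rank has dropped by at
least $4-1-1=2$. Lemma~\ref{lem:chain} and \eqref{eq:thin} show that the entry
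for $y$ returned by the second call is the required candidate.

\mypara{Case 3: the witness is a long comb with $e=0$ and $w=p$.} We use
Enclose. The fence has at most $36$ paths, so
\begin{equation}\label{eq:buy}
\pi_{\alpha_{b-1}}(D'\mid D)\ \ge\ -36\cdot2L_i\ =\ -216\,t^{i+1}\ \ge\ -216\,t\,c(P).
\end{equation}
Call a vertex of a tooth \emph{inner} if its root path in that tooth avoids
$V(D)\cup V(\cF)$. The inner vertices of a tooth form a subtree with the same
root, or there are none. The remaining vertices form \emph{outer} subtrees. The
root of an outer subtree lies in $V(D)\cup V(\cF)$, at distance at most
$c(P)+t^i\le L_i$ from $D$. It therefore belongs to $D'$. Give each mark to one
inner or outer subtree that contains it.

View each outer subtree as a short level-$i$ comb whose spine is its root, and
apply Lemma~\ref{lem:thin}. All the resulting combs together form a
level-$(i-1)$ bundle with labels $(a,m)$ for the first call of Enclose. Its
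rank is $4i+3a+m-1$. By \eqref{eq:thin}, its price is at most $\Lambda$ times
the cost of the outer subtrees, plus $3t$ for each of their marks.

Now consider the comb formed by $P$ and the inner subtrees. By (F3) its marks
lie in $A'$, and $|A'|<\tau^{a-p}$. Since $a\ge1$, we have $p\le h$. So this
comb is a witness for the second call, with labels $(a-p,m,2p,0,0)$. Its rank
has changed by $-3p+2p\le-1$. Moreover $\rho(b-1,2p)\le\rho(b,p)-216\,t$. Thus
the two new prices sum to at most $\Psi-216\,t\,c(P)$. Starting from
\eqref{eq:buy}, two applications of Lemma~\ref{lem:chain} give the required
candidate.

\mypara{Case 4: the witness is a long comb with $e>0$ or $w<p$.} We use Cut.
By (F1) and (F2), every vertex of $V(P)\cap R$ has an image in $H$. The first
vertex of $P$ is a separator vertex.

Start a new \emph{segment} of $P$ at each separator vertex. A segment ends at
the start of the next one, or at $y$ if it is the last. It \emph{owns} its
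first vertex and the subsequent vertices of $V(P)\cap R$ that come before the
next separator vertex. Apply Lemma~\ref{lem:group} to the segments, weighted by
cost, with $\lambda=t^i$. This divides $P$ into consecutive paths
$P_1,\dots,P_J$ with $J\le q$. Let $P_j$ run from $u_{j-1}$ to $u_j$, so that
$u_J=y$.

Give each tooth to the path whose segments own its root. Give each mark to one
path that has a tooth containing it. We obtain level-$i$ combs
$W_j=(P_j,\cT_j,M_j)$ with
\begin{equation}\label{eq:cutprice}
\sum_{j=1}^J\Psi_{b-1,p}(W_j)=\Psi-c(P)/h\ \le\ \Psi-2q\eta .
\end{equation}

\emph{Claim. Let $Z'$ be a gate of round $j$ that contains $u_{j-1}$. Then
$W_j$ is a witness of smaller rank, with the same label $p$, for one of the
calls \eqref{call:short} or \eqref{call:part} made for $Z'$.}

If $W_j$ is short, it is a witness for \eqref{call:short} with unchanged
labels, and its rank is smaller by one. Otherwise $P_j$ is a single segment.
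The vertices it owns, apart from $u_{j-1}$, form a path of non-separator
vertices in $H$. So they lie in a single part $U$; if there are none, take any
part. We show that $W_j$ is a witness for \eqref{call:part} with this $U$.
Conditions (F1) and (F2) hold by construction.

For (F3), let $Q$ be a root path of a tooth of $W_j$ that avoids
$V(D(Z'))\cup V(\cF_{U,Z'})$. Its root is not $u_{j-1}$, so the root lies in
$R_U$. Suppose that $Q$ has a first vertex $x$ outside $R_U$. The vertices
before $x$ avoid $V(D)\cup V(\cF)$, and $x\notin V(D)$. By (F3) for the given
witness, $x\in V(\cF)$ or $x\in R\setminus Z$. Following $P$ and then $Q$, we
reach $x$ from $Z$ at cost at most $L_i$, and all earlier vertices are in $R$.
So $x$ has an image in $H$. This image is adjacent to a vertex of $U$, and
hence lies in $U$ or on a boundary path of $U$. If $x\in V(\cF)$, its fence
path belongs to $\cF_{U,Z'}$. If $x\in R\setminus Z$, then $x$ is an ordinary
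vertex of a boundary path, so $x\in V(\cF_{U,Z'})\cup Z'$. Both possibilities
contradict the choice of $Q$. This proves (F3).

For the labels we use \eqref{eq:shrink} and $\tau\ge2t$. If $e>0$, the new
fence has at most $18t^{e-1}+18\le36t^{e-1}$ paths, and we replace $e$ by
$e-1$. If $e=0$, the new fence has at most $36$ paths, and we replace $w$ by
$w+1\le p$. The other labels stay the same. The rank drops by one, which proves
the claim.

\smallskip
We now show, by induction on $j\le J$, that $\cC_j$ has a member $Y_j$
containing $u_j$ with
\[
\pi_{\alpha_{b-1}+j}(Y_j\mid D)\ \ge\ g_D(M_1\cup\dots\cup M_j)
 -\sum_{l\le j}\Psi_{b-1,p}(W_l)-2j\eta .
\]
For $j=0$ take $Y_0=D$. For $j\ge1$, Lemma~\ref{lem:gates} and
\eqref{eq:select} give a gate $Z'$ of round $j$ that contains $u_{j-1}$ and
satisfies
\[
\pi_{\alpha_{b-1}+j-1}(D(Z')\mid D)\ \ge\
\pi_{\alpha_{b-1}+j-1}(Y_{j-1}\mid D)-2\eta .
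\]
Let $Y_j$ be the entry for $u_j$ returned by the call in the claim. The
induction hypothesis on $b$ gives
$\pi_{\alpha_{b-1}}(Y_j\mid D(Z'))\ge g_{D(Z')}(M_j)-\Psi_{b-1,p}(W_j)$, and
Lemma~\ref{lem:chain} completes the step. By \eqref{eq:cutprice}, $Y_J$ is the
required candidate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planar-oracle}]
Return $\Fresh(\{r\},V,h,9h)[r]$. Given $T^*$ and $M$ as in the definition of
an oracle, take the level-$h$ comb with spine $\{r\}$, single tooth $T^*$ and
marks $M$. With labels $(h,h,1,0,0)$ it is a witness of rank $8h+1\le9h$. Its
price is $\Lambda c(T^*)+3t|M|\le\Lambda(c(T^*)+|M|)$. By
Lemma~\ref{lem:main}, the algorithm is an $(\alpha_{9h},\Lambda)$-oracle.

By Lemma~\ref{lem:gates}, a call makes $O(\tau^2t^3h)$ recursive calls. Its
remaining work is polynomial. The depth is at most $9h$, so the total number of
calls is $(\tau th)^{O(h)}=n^{O(1)}h^{O(h)}$.
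\end{proof}

\section{An Oracle for General Undirected Graphs}\label{sec:undir}

Let $\ell$ be the least integer with $t^\ell\ge40t^2h$. Thus
$\ell=O(1+\log h/\log t)$.

\begin{theorem}\label{thm:undir-oracle}
Undirected graphs have an $(O(th),16)$-oracle with running time
$n^{O(\ell)}h^{O(h)}$.
\end{theorem}

Let $B(v,\lambda)=\{u:d(v,u)\le\lambda\}$ and $\eta_i=t^{i-\ell}$. The
\emph{net} of a vertex $s$ at level $i$ is built as follows. Scan the vertices
$v\in B(s,t^i)$ in nonincreasing order of $|B(v,\eta_i)|$. Append $v$ to the
net if its distance from every earlier net point exceeds $2\eta_i$. Let $\Pi_x$
consist of $s$ and the first $\tau^x$ net points, or all of them if there are
fewer.

\begin{lemma}\label{lem:net}
If $v\in B(s,t^i)$ and $d(\Pi_x,v)>2\eta_i$, then
$|B(v,\eta_i)|\le\tau^{-x}|B(v,t^{i+2})|$.
\end{lemma}
\begin{proof}
At least $\tau^x$ net points were chosen before $v$ was scanned, since
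otherwise $v$ would be within $2\eta_i$ of $\Pi_x$. Their balls of radius
$\eta_i$ are disjoint, and each is at least as large as $B(v,\eta_i)$. All of
them lie in $B(s,2t^i)\subseteq B(v,3t^i)\subseteq B(v,t^{i+2})$.
\end{proof}

The procedure $\Walk$ receives a partial solution $D$, a vertex $s\in V(D)$, a
level $i$, a depth bound $b$ and an integer \emph{credit} $\sigma\ge0$. Using
$\Pi_x$ as the set of cut points consumes $x$ units of credit.

\mypara{Procedure $\Walk(D,s,i,b,\sigma)$.}
Let $\cC=\{\Greedy(D)\}$. If $i\ge1$ and $b\ge1$, perform both steps below.
Then return $\Select_D(\cC,\alpha_b)$.
\begin{enumerate}
\item Add all entries of $\Walk(D,s,i-1,b-1,\sigma)$ to $\cC$.
\item For each $x=0,\dots,\sigma$, set $\cC_0=\{D\}$ and run rounds
$j=1,\dots,q$. Round $j$ computes the table
$X[\cdot]=\Select_D(\cC_{j-1},\alpha_{b-1}+j-1)$. It lets $\cC_j$ consist of
all entries of
\[
\Walk(X[s'],s',i',b-1,\sigma-x)\qquad\text{for }s'\in\Pi_x
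\text{ and }i'\in\{i-1,i\},
\]
and adds $\cC_j$ to $\cC$.
\end{enumerate}

A \emph{route} $P$ is a sequence of at least two vertices whose interior terms
are distinct. The interior terms are its \emph{marks}. Its length $c(P)$ is the
sum of the distances between consecutive terms. For a set $M\ne\emptyset$ and
$j\in\mathbb Z$, let $a_j(M)$ be the least integer $a$ such that
$|B(v,t^j)|\le\tau^a$ for all $v\in M$. This number lies in $[0,h]$ and is
nondecreasing in both $j$ and $M$.

\begin{lemma}\label{lem:walk}
Consider a call $\Walk(D,s,i,b,\sigma)$ and a route $P$ from $s$ to $y$ with
marks $M$. Suppose that $M=\emptyset$, or that the following hold, where
$a_j=a_j(M)$:
\[
\textup{(U1)}\ \ c(P)+4\eta_i\,a_{i-\ell}\le t^i,\qquad
\textup{(U2)}\ \ b\ge i+a_{i-\ell},\qquad
\textup{(U3)}\ \ \sigma\ge2i+2\sum_{j=i-\ell}^{i+2}a_j .
\]
Then the returned table satisfies
$\pi_{\alpha_b}(X[y]\mid D)\ge g_D(M)-(1+1/h)^b\,c(P)-|M|$.
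\end{lemma}

\begin{proof}
If $M=\emptyset$ or $i=0$, every mark is within distance $1$ of $s$, and
$d(s,y)\le c(P)$. The claim then follows from Lemma~\ref{lem:greedy}. Otherwise
$i,b\ge1$, and we use induction on $b$.

If $c(P)\le t^{i-1}/2$, then $P$ satisfies the conditions for the call in
step~1. Indeed, (U1) follows from $4\eta_{i-1}h\le t^{i-1}/2$, and the other
two follow from the monotonicity of $a_j$. So assume that $c(P)>t^{i-1}/2$. Let
\[
x=2(a_{i+2}-a_{i-\ell})+2 .
\]
By (U3), $x\le\sigma$. Call a mark $v$ \emph{near} if some $\phi(v)\in\Pi_x$ is
within distance $2\eta_i$ of it. All marks lie in $B(s,t^i)$ by (U1). So by
Lemma~\ref{lem:net}, every nonempty set $M'$ of marks that are not near
satisfies
\begin{equation}\label{eq:sparse}
a_{i-\ell}(M')\ \le\ a_{i+2}-x\ =\ a_{i-\ell}-x/2-1 .
\end{equation}

Put a near mark in bucket $\lfloor2\lambda/t^{i-1}\rfloor$, where $\lambda$ is
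the length of $P$ up to that mark. There are at most $2t+1$ buckets. For each
nonempty bucket, with first mark $u$ and last mark $u'$, insert $\phi(u)$ just
before $u$ and $\phi(u')$ just after $u'$. Cut the sequence at the inserted
terms. This gives at most $4t+3\le q$ consecutive routes. Each starts in
$\Pi_x$, and their marks partition $M$. An insertion adds at most $4\eta_i$ to
the length, so the total length is at most
\[
c(P)+20t\,\eta_i\ \le\ c(P)+\frac{t^{i-1}}{2h}\ \le\ (1+1/h)\,c(P).
\]
We check that each new route satisfies the hypothesis of the lemma with depth
bound $b-1$ and credit $\sigma-x$.

A route that spans a bucket is given level $i-1$. Its length is at most
$t^{i-1}/2+4\eta_i$, and $4\eta_i+4\eta_{i-1}h\le t^{i-1}/2$. So (U1) holds.
Condition (U2) follows from monotonicity. The right side of (U3) drops by at
least $2+2a_{i+2}-2a_{i-\ell-1}\ge x$.

Any other route is given level $i$. It has no near mark, and its length is at
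most $c(P)+4\eta_i$. If it has no marks, there is nothing to check. Otherwise
\eqref{eq:sparse} shows that $a_{i-\ell}$ drops by at least $x/2+1$. This
implies all three conditions.

Now follow the rounds of step~2 for this $x$. In round $j$, use the call for
the start and the level of the $j$th route. By \eqref{eq:select}, the induction
hypothesis and Lemma~\ref{lem:chain}, the list $\cC_j$ has a member $Y_j$ that
contains the end of the $j$th route and satisfies
\[
\pi_{\alpha_{b-1}+j}(Y_j\mid D)\ \ge\
g_D(M_{\le j})-(1+1/h)^{b-1}c_{\le j}-|M_{\le j}| .
\]
Here $M_{\le j}$ and $c_{\le j}$ are the marks and the total length of the
first $j$ routes. Taking the last route and using \eqref{eq:select} proves the
lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undir-oracle}]
Let $\sigma_0=2(\ell+4)h$ and return $\Walk(\{r\},r,h,2h,\sigma_0)[r]$. Given
$T^*$ and $M$, take the route from $r$ to $r$ that lists $M$ in depth-first
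order of $T^*$. Its length is at most $2c(T^*)\le t^h/2$, so it satisfies the
hypothesis of Lemma~\ref{lem:walk}. Since $(1+1/h)^{2h}<8$, the algorithm is an
$(\alpha_{2h},16)$-oracle.

Let $K(b,\sigma)$ be the largest number of calls in a recursion with depth
bound $b$ and credit $\sigma\le\sigma_0$. Then $K(0,\sigma)=1$ and
\[
K(b,\sigma)\le1+K(b-1,\sigma)+\sum_{x=0}^{\sigma}2q(\tau^x+1)\,K(b-1,\sigma-x).
\]
By induction, $K(b,\sigma)\le\tau^\sigma(2+4q(\sigma_0+1))^b$. Since
$\tau^h=n^{O(1)}$ and $t^h=n^{O(1)}$, we get
$K(2h,\sigma_0)=n^{O(\ell)}h^{O(h)}$.
\end{proof}

\section{Single- and Multi-Rooted Problems via a Density Argument}
\label{sec:density}

We finish with the usual greedy covering argument. As in \cite{CJKZZ}, several
roots are handled by trying each of them in every iteration.

\begin{lemma}\label{lem:cover}
Suppose that a class of graphs closed under subgraphs has an
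$(\alpha,\Lambda)$-oracle. Then the polymatroid Steiner problem on this class,
with any number of roots, has an $O(\alpha\Lambda\log k)$-approximation that
uses polynomially many oracle calls and polynomial additional time.
\end{lemma}
\begin{proof}
Let $\lambda\ge0$ be least such that the edges of cost at most $\lambda$
contain a feasible solution. Then $\lambda\le\opt\le n\lambda$, and the case
$\lambda=0$ is trivial. We try $O(\log n)$ scalings of the costs, one of which
satisfies $t^h/8\le\opt\le t^h/4$. We return the cheapest feasible solution
found.

For a given scaling, let $\mu=2\Lambda t^h$ and start with $X$ equal to the set
of roots. Repeat the following while $\Delta=k-f(X)$ is positive. Let
$g=(\mu/\Delta)f_X$. For each root $r$, call the oracle on the subgraph
reachable from $r$. If some output $Y$ has $\pi_\alpha(Y\mid\{r\})>0$, add one
such $Y$ to $X$. Otherwise abandon this scaling.

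Since $g(\{r\})=0$, an accepted output satisfies
\begin{equation}\label{eq:density}
c(Y)<\alpha\mu\,f_X(Y)/\Delta .
\end{equation}
In particular it contains a new terminal, so at most $N$ outputs are accepted.

Consider the correct scaling. Some optimal solution is a disjoint union of
trees $T_r$, one for each root. Let $M$ be a minimal subset of its vertices
with $f(M)=k$. By minimality and submodularity, each vertex of $M$ adds at
least $1$ to the value of any set of other vertices of $M$. Hence
$|M|\le\kappa<t^h$. Let $M_r=M\cap V(T_r)$. In every iteration,
\[
\sum_r g_{\{r\}}(M_r)\ \ge\ g(M)\ =\ \mu\ >\
\Lambda\sum_r\bigl(c(T_r)+|M_r|\bigr).
\]
So some oracle call has positive profit, and this scaling is never abandoned.
An iteration lowers the integer $\Delta$ by $f_X(Y)$. Summing
\eqref{eq:density} bounds the final cost by
$\alpha\mu(1+\ln k)\le16\alpha\Lambda(1+\ln k)\,\opt$. Deleting redundant edges
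turns $X$ into a union of rooted trees.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:planar}, \ref{thm:undir}
and~\ref{thm:multi}]
Combine Lemma~\ref{lem:cover} with Theorems~\ref{thm:planar-oracle}
and~\ref{thm:undir-oracle}. For any number of roots we obtain the following
bounds.
\[
\begin{array}{lll}
 & \text{ratio} & \text{time}\\[2pt]
\text{planar digraphs} & O(t^3h\log(2h)\log k) & n^{O(1)}h^{O(h)}\\[2pt]
\text{undirected graphs}\quad & O(th\log k) & n^{O(1+\log h/\log t)}h^{O(h)}
\end{array}
\]
Take $t=\max\{2,\lceil(\log_2\kappa)^{\delta}\rceil\}$, with $\delta=\eps/4$ in
the planar case and $\delta=\eps$ in the undirected case. Then
$h\le1+\log_2\kappa/\log_2t$, and so $h=t^{O(1/\eps)}$. It follows that
$h^h=(t^h)^{O(1/\eps)}=n^{O(1/\eps)}$, and both running times are
$n^{O(1/\eps)}$. Substituting $t$ and $h$ gives the stated ratios. The choice
$t=2$ gives Remark~\ref{rem:tradeoff}.
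\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:sep} (Multiway Path Separators)}\label{app:sep}

Discard loops and parallel edges. If $H$ has at most two vertices, take all
root paths and one empty part. Otherwise we use the following standard
construction (see \cite{Epp}). Triangulate $H$, and join two faces when they
share an edge outside the spanning tree. The faces then form a tree of maximum
degree three. Giving each face the union of the root paths to its three corners
as a bag yields a tree decomposition of $H$.

Root the decomposition tree, and assign the weights of each vertex of $H$ to
one node whose bag contains it. For each weight function separately, process
the nodes from the leaves upward. Select a node if the weight remaining in its
subtree exceeds a $1/\tau$ fraction of the total, and then discard that weight.
This selects fewer than $\tau$ nodes per function. Also select the root, and
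close the selected set under lowest common ancestors. The closure at most
doubles the size, so $O(\tau)$ nodes are selected.

Removing the selected nodes leaves $O(\tau)$ components, because the degree is
at most three. Each component carries at most a $1/\tau$ fraction of each
weight. By the closure property, each is adjacent to at most two selected
nodes.

Output the root paths of the selected bags. A vertex on none of these paths has
all its bags in a single component. Group such vertices by component to form
the parts, adding an empty part if necessary. This gives item 1.

Let $v$ be a neighbor of a part $U$ with $v\notin U$. Then $v$ occurs in a bag
of the component of $U$, and also in a selected bag. The bags containing $v$
form a subtree, so $v$ occurs in the bag of a selected node adjacent to that
component. There are at most two such bags, and each is a union of three root
paths. This gives item 2. \qed

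\end{document}
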